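\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rmk}[theo]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\V{\mathbb V}
\def\LL{\mathcal L}
\def\DD{\mathcal D}
\def\TT{\mathcal T}
\def\bH{\mathbf H}
\def\1{\mathbf 1}
\def\e{\varepsilon}
\def\tr{\operatorname{tr}}

\begin{document}
\title[Deformed heavy tailed matrices]{Spectral measure and mobility edges of arbitrarily deformed heavy tailed random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_N$ be a Wigner matrix whose entries have tails of index $\alpha\in(0,2)$, and let $A_N$ be any deterministic symmetric matrix of bounded norm. We determine the limiting spectrum of $A_N+X_N$ and its spectral type. The eigenvalue distribution is governed by one scalar equation and has a continuous positive density. The limiting spectral measure of a typical coordinate is pure point on a deterministic closed set and absolutely continuous on its complement. Thus the noise leaves no singular continuous spectrum, whatever $A_N$ is. We identify this closed set exactly, through the Green function of $A_N$ in an independent stable potential. It is empty unless $\alpha<1$ and $A_N$ is asymptotically sparse. We also find the limiting spectrum of heavy tailed covariance matrices with a general population matrix.
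\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the eigenvalues and eigenvectors of an arbitrary real symmetric matrix to which heavy tailed noise is added. Fix $\alpha\in(0,2)$ and put $\beta=\alpha/2$. Let $(x_{ij},i\le j)$ be i.i.d.\ symmetric real variables with
$$\P(|x_{ij}|\ge u)=L(u)u^{-\alpha},\qquad a_N:=\inf\{u:\P(|x_{ij}|\ge u)\le 1/N\},$$
where $L$ is slowly varying. Let $X_N$ be the symmetric $N\times N$ matrix with entries $x_{ij}/a_N$, and
$$H_N=A_N+X_N,\qquad \sup_N\|A_N\|\le K .$$
The matrices $A_N$ are deterministic, real and symmetric. Nothing else is assumed about them. Since $K\ge1$ is arbitrary, the noise may be as weak as we please compared with $A_N$.

For noise of finite variance, the limiting spectrum of $H_N$ is determined by that of $A_N$ through Pastur's equation \cite{Pa}, and it has a continuous density \cite{Bi}. For heavy tails, the case $A_N=0$ was treated by Ben Arous and Guionnet \cite{BAG}, following Cizeau and Bouchaud \cite{CB}. Belinschi, Dembo and Guionnet \cite{BDG} treated i.i.d.\ diagonal $A_N$, and asked whether the eigenvectors of heavy tailed matrices are concentrated or spread out. When $A_N$ is not diagonal, the row by row recursion of these papers no longer closes. Male \cite{Ma} proved by the method of moments that a limit exists if $A_N$ converges in distribution of traffics, and that it depends on more than the spectrum of $A_N$. The underlying structure is freeness over the diagonal \cite{ACDGM}.

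The eigenvectors have been studied for $A_N=0$. Tarquini, Biroli and Tarzia \cite{TBT} predicted that for $\alpha<1$ a mobility edge, the solution of an explicit equation $\lambda(E)=1$, separates extended from localized states. Both behaviors were found in \cite{BG1,BG2}, and GOE statistics in \cite{ALY}. Aggarwal, Bordenave and Lopatto \cite{ABL} proved delocalization on $\{\lambda>1\}$ and localization on the unbounded components of $\{\lambda<1\}$, in the sense of the limiting resolvent. Their proof uses that the local limit of $X_N$ is a tree \cite{BCC}.

A general $A_N$ may have short cycles, dense rows and any spectral type. For instance it may be a lattice Hamiltonian with singular continuous spectrum, or one at an Anderson transition. We show that $H_N$ nevertheless always has the same simple phase diagram.

We begin with the eigenvalues. Powers are taken with argument in $[0,\pi]$. Let $S$ be the positive stable variable with $\E e^{-tS}=\exp(-\Gamma(1-\beta)t^\beta)$, and let $\mathbf S$ be a diagonal matrix of i.i.d.\ copies of $S$. For $\Im z\ge0$ and $w\in\C^+=\{\Im w>0\}$ put
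\begin{align*}
\Phi_N(z,w)&=\frac1N\sum_{x=1}^N\E\Big[\big((A_N-z-w\mathbf S)^{-1}_{xx}\big)^\beta\Big],\\
\Psi_N(z,w)&=\frac1N\,\E\tr(A_N-z-w\mathbf S)^{-1}.
\end{align*}
These functions are locally bounded and equicontinuous (see Section \ref{sec:eq}). We pass to a subsequence along which they converge to $\Phi$ and $\Psi$.

\begin{theo}\label{th:global}
For $\Im z\ge0$ the equation
\begin{equation}\label{eq:w}
w^\beta=\Phi(z,w)
\end{equation}
has a unique solution $w(z)\in\C^+$. The function $w$ is bounded and continuous on $\{\Im z\ge0\}$ and analytic in $\C^+$. Almost surely, the eigenvalue distribution of $H_N$ converges weakly to the probability measure $\mu$ with
$$\int\frac{d\mu(t)}{t-z}=\Psi(z,w(z)).$$
It has the continuous and strictly positive density $\pi^{-1}\Im\Psi(E,w(E))$ on $\R$.
\end{theo}

Let $\psi_k$ be an orthonormal basis of eigenvectors of $H_N$, with eigenvalues $E_k$, and let $o$ be a uniformly chosen coordinate. The eigenvectors enter through the random probability measure
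$$\nu_N=\sum_k\psi_k(o)^2\,\delta_{E_k}.$$
We pass to a further subsequence along which $\nu_N$ converges in law to a random probability measure $\nu$, and set
$$\LL=\Big\{E\in\R:\int\frac{d\nu(t)}{(t-E)^2}<\infty\ \text{ a.s.}\Big\},\qquad \DD=\R\setminus\LL .$$
The next two theorems are our main results.

\begin{theo}\label{th:type}
The set $\LL$ is closed. Almost surely, $\nu$ is pure point on $\LL$, and it is absolutely continuous on $\DD$ with an almost everywhere positive density. In particular $\nu$ has no singular continuous part.
\end{theo}

To identify $\LL$, call $(A_N)$ \emph{sparse} if
\begin{equation}\label{eq:sparse}
\lim_{\delta\to0}\lim_{N\to\infty}\frac1N\sum_{x,y}A_N(x,y)^2\,\1_{|A_N(x,y)|\le\delta}=0 .
\end{equation}
We may assume that the inner limit exists for all rational $\delta$. The entries of modulus larger than $\delta$ form a weighted graph of degree at most $K^2/\delta^2$. We may also assume that for all but countably many $\delta$ this graph, rooted at $o$, converges in the local weak sense. The limits are nested. In the sparse case we denote their union by $(\V,A,o)$. It is a unimodular random network \cite{AL}, and $\|A\|\le K$ on $\ell^2(\V)$.

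Given $E\in\R$, define $p_+,p_->0$ by $p_++e^{i\pi\beta}p_-=w(E)^\beta$. At each $y\in\V$ put an independent Poisson process $(u_{yj})_j$ with intensity $\beta p_\pm|u|^{-1-\beta}du$ on $\R_\pm$. Consider the Anderson model
$$B_E=A-E-V,\qquad V_y=\sum_ju_{yj}.$$
If $B_Ev=e_o$ has almost surely a solution $v\in\ell^2(\V)$, define for $\sigma,\sigma'\in\{+,-\}$
\begin{equation}\label{eq:m}
m_{\sigma\sigma'}(s)=\frac1{p_\sigma}\,\E\Big[|v_o|^\beta\,\1_{\sigma v_o>0}\sum_{y\in\V}\ \sum_{j:\,\sigma'u_{yj}>0}\Big(\frac{|v_y|^2|u_{yj}|}{|v_o|}\Big)^s\Big].
\end{equation}
Let $\lambda(E)$ be the largest eigenvalue of the $2\times2$ matrix $m(1/2)$. Put $\lambda(E)=\infty$ if an entry is infinite, if $v$ fails to exist with positive probability, or if $(A_N)$ is not sparse.

\begin{theo}\label{th:edge}
We have $\LL=\{E:\lambda(E)\le1\}$. In particular, if $\alpha\ge1$ or if $(A_N)$ is not sparse, then $\nu$ is absolutely continuous on all of $\R$.
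\end{theo}

Thus the mobility edges are determined by a weighted $\ell^1$ norm of the Green function of $B_E$. For $A_N=0$, the characteristic polynomial of $m(1/2)$ is the quadratic equation of \cite{TBT,ABL}. In terms of $H_N$ the two phases have the following meaning.

\begin{cor}\label{cor}
Let $I$ be a compact interval.

\noindent{\rm(a)} If $I\subset\DD$, then $N^{-1}\E\sum_{E_k\in I}\|\psi_k\|_4^4\to0$. Moreover there is $C$ such that for all intervals $J\subset I$,
$$\lim_{N\to\infty}\frac1N\sum_x\E\Big(\sum_{E_k\in J}\psi_k(x)^2\Big)^2\le C\mu(J)^2 .$$
{\rm(b)} If $I\subset\LL$ and $\e>0$, there is $M$ such that for all $T<\infty$,
$$\limsup_{N\to\infty}\E\min_{|F|\le M}\ \sup_{|t|\le T}\big\|\1_{F^c}\,e^{-itH_N}\1_I(H_N)e_o\big\|^2\le\e ,$$
where $F$ ranges over sets of coordinates.
\end{cor}

Both phases do occur for every deformation of bounded degree, if $\alpha<1$ is close to $1$.

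\begin{prop}\label{prop:both}
Let $\alpha<1$. If the number of non-zero entries per row of $A_N$ is bounded, then $\DD$ is bounded. There is $\alpha_0(K)<1$ such that $\DD\ne\emptyset$ whenever $\alpha>\alpha_0(K)$.
\end{prop}

\begin{rmk}
Theorem \ref{th:type} is a counterpart, for the spectral measure of a single coordinate, of Belinschi's theorem \cite{Be} that a free convolution of non-degenerate laws has no singular continuous part. As in \cite{ABL}, our statements take $N\to\infty$ before the spectral window shrinks. We do not determine the support size of individual eigenvectors or the local eigenvalue statistics. Unlike $\nu$, these can be sensitive to changes of $A_N$ of vanishing norm.
\end{rmk}

Finally, let $X_{N,M}$ be the $N\times M$ matrix with i.i.d.\ entries $x_{ij}/a_N$, where $M/N\to\gamma\in(0,\infty)$. Let $P_N$ be deterministic and real symmetric, with $K^{-1}\le P_N\le K$. Suppose, as we may along a subsequence, that for $z,w\in\C^+$
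$$\frac1N\sum_x\E\Big[\big((-zP_N^{-1}-w\mathbf S)^{-1}_{xx}\big)^\beta\Big]\to\widetilde\Phi(z,w),\qquad \frac1N\E\tr(-z-w\mathbf SP_N)^{-1}\to\widetilde\Psi(z,w).$$
The following is the heavy tailed analog of Silverstein's equation \cite{Si}. The case $P_N=I$ is in \cite{BDG}.

\begin{theo}\label{th:cov}
Almost surely, the eigenvalue distribution of $P_N^{1/2}X_{N,M}X_{N,M}^tP_N^{1/2}$ converges weakly to the probability measure $\widetilde\mu$ with $\int z(t-z^2)^{-1}d\widetilde\mu(t)=\widetilde\Psi(z,w_2)$ for $z\in\C^+$. Here $(w_1,w_2)$ is the unique solution in $(\C^+)^2$ of
$$w_1^\beta=\widetilde\Phi(z,w_2),\qquad w_2^\beta=\gamma\,\E\big[\big((-z-w_1S)^{-1}\big)^\beta\big].$$
\end{theo}

In Section \ref{sec:2} we show that the noise acts on $A_N$ as an i.i.d.\ complex potential. In Section \ref{sec:3} we show that this potential can become real only if $A_N$ is sparse, and we prove Theorem \ref{th:global}. Theorems \ref{th:type} and \ref{th:edge} are proved in Section \ref{sec:4}, where the scale invariance of the noise reduces the problem to a branching random walk with two types. Sections \ref{sec:5} and \ref{sec:6} contain the proofs of Proposition \ref{prop:both} and Theorem \ref{th:cov}.

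The idea of testing the stability of a real self-energy, and the role of the exponent $1/2$, go back to Abou-Chacra, Anderson and Thouless \cite{AAT}. Rigorous criteria on trees are due to Aizenman and Warzel \cite{AW} and to \cite{ABL}.

\section{Truncation, replication and the limiting equation}\label{sec:2}

We write $\eta=\Im z$, and $c,C$ for positive constants which may change from line to line. For Poisson processes we use the Mecke formula, the Poincar\'e inequality and the formula for the derivative in the intensity; see \cite{LP}.

\subsection{Stable sums}
Let $(\xi_j)$ be a Poisson process on $(0,\infty)$ with intensity $\beta\xi^{-1-\beta}d\xi$, so that $\sum_j\xi_j$ has the law of $S$. Let $g_j$ be i.i.d.\ copies of a variable $g$ with $\Im g\ge0$ and $0<\E|g|^\beta<\infty$. Put
\begin{equation}\label{eq:Sigma}
\Sigma=\sum_j\xi_jg_j,\qquad w^\beta=\E g^\beta,\qquad b^\beta=\E|g|^\beta,\qquad\kappa^\beta=\E(\Im g)^\beta .
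\end{equation}
The non-zero points $u_j=\xi_jg_j$ form a Poisson process whose intensity $\Lambda$ is given by
\begin{equation}\label{eq:polar}
\int f\,d\Lambda=\E\Big[|g|^\beta\int_0^\infty f(rg/|g|)\,\beta r^{-1-\beta}dr\Big].
\end{equation}
The variables $\Im\Sigma$ and $\sum_j|u_j|$ have the laws of $\kappa S$ and $bS$. Since $g^\beta$ lies in a sector of angle $\pi\beta$, we have $\cos(\pi\beta/2)\,b^\beta\le|w|^\beta\le b^\beta$.

Write $w^\beta=p_++e^{i\pi\beta}p_-$ with $p_\pm\ge0$. Let $V$ be the sum of the points of a Poisson process with intensity $\beta p_\pm|u|^{-1-\beta}du$ on $\R_\pm$. We say that $V$ has parameter $w$. Part (a) below is the Cauchy projection familiar from \cite{MD}.

\begin{lem}\label{lem:stable}
{\rm(a)} If $f$ is bounded and continuous on $\overline{\C^+}$ and analytic in $\C^+$, then $\E f(\Sigma)=\E f(wS)=\E f(V)$.

\noindent{\rm(b)} The variable $V$ has a density $\rho_V(t)\le C\min(|w|^{-1},|w|^\beta|t|^{-1-\beta})$. For $\Im D<0$ and $0<r<1$,
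$$\E\,\Im(D-\Sigma)^{-1}\le C|w|^{-1},\qquad \E|D-\Sigma|^{-r}\le C_r|w|^{-r}.$$
{\rm(c)} If $w\in\C^+$, then $\rho_V$ is continuous and positive. The conditional expectation given $V$ of the number of its points of modulus at least $1$ is bounded below by a constant $c(w)>0$.
\end{lem}

\begin{proof}
For $t\ge0$ and $U\in\{\Sigma,wS,V\}$, the exponential formula gives
\begin{equation}\label{eq:char}
\E e^{itU}=\exp\big(-\Gamma(1-\beta)\,t^\beta e^{-i\pi\beta/2}w^\beta\big).
\end{equation}
If $Y$ is an independent standard Cauchy variable, this is also the characteristic function of $\Re U+Y\Im U$ at $t$. That variable thus has the law of $V$, and (a) follows from the Poisson integral formula.

The first bound on $\rho_V$ follows from \eqref{eq:char}. The second bound, and the first claim in (c), hold because $V$ has the law of $p_+^{1/\beta}S-p_-^{1/\beta}S'$ with $S'$ an independent copy of $S$. For the rest of (b), apply (a) to $(D-u)^{-1}$ and to its $r$-th power, which lies in a sector of angle $\pi r$. By the Mecke formula, the conditional expectation in (c) at $V=t$ is
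$$\rho_V(t)^{-1}\int_{|u|\ge1}\rho_V(t-u)\,\beta p_\pm|u|^{-1-\beta}du .$$
The integral is at least $c(1+|t|)^{-1-\beta}$, and we conclude by (b).
\end{proof}

\subsection{Truncation}
Call a complex symmetric matrix $M$ dissipative if $\Im M\le0$. Its resolvent $G=(M-z)^{-1}$ has norm at most $1/\eta$. The diagonal entries of $G$ lie in the disc $\mathbb D=\{g:\Im g\ge\eta|g|^2\}$.

Suppose that $M,M'$ are dissipative and $M-M'=R+R'$, with $\operatorname{rank}R\le\e N$ and $\|R'\|_{\rm HS}^2\le\e^2N$. Then $G-G'$ has norm at most $2/\eta$, and it differs from $-GR'G'$ by a matrix of rank at most $\e N$. Hence
\begin{equation}\label{eq:stab}
\frac1N\sum_x|G_{xx}-G'_{xx}|\le\frac1N\tr|G-G'|\le\frac{2\e}\eta+\frac{\e}{\eta^2}.
\end{equation}
In particular, changing an i.i.d.\ diagonal by amounts which are small in probability changes $G_{oo}$ by an amount which is small in probability.

Let $\theta_\delta(dh)=\beta|h|^{-1-\alpha}\1_{\delta<|h|<1/\delta}\,dh$. Let $X_N^\delta$ be the symmetric matrix with zero diagonal whose entries above the diagonal are the sums of independent Poisson processes of intensity $\theta_\delta/N$. By regular variation, for large $N$:
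\begin{itemize}
\item the mean number of entries of $X_N$ of modulus at least $1/\delta$ is $O(\delta^\alpha N)$;
\item the sum of the squares of the entries of modulus at most $\delta$ has mean $O(\delta^{2-\alpha}N)$;
\item the other entries can be coupled with those of $X_N^\delta$ so that, apart from $o(N)$ of them, the squared differences sum to $o(N)$.
\end{itemize}
So $X_N$ may be replaced by $X_N^\delta$ in \eqref{eq:stab}, with an error which vanishes as $N\to\infty$ and then $\delta\to0$. The same decomposition shows that $\E\nu_N$ is tight, so that the limit $\nu$ exists along a subsequence.

\subsection{The limiting equation}\label{sec:eq}
From now on $g(z)=\int(t-z)^{-1}d\nu(t)$, and $\Sigma(z)$, $w(z)$, $b(z)$, $\kappa(z)$ are defined from it by \eqref{eq:Sigma}.

\begin{prop}\label{prop:rde}
Fix $z\in\C^+$, and let $\Sigma_1,\dots,\Sigma_N$ be i.i.d.\ copies of $\Sigma(z)$. Then $(A_N-z-\operatorname{diag}(\Sigma_x))^{-1}_{oo}$ converges in law to $g(z)$.
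\end{prop}

We take many copies of $A_N$ and gradually move the noise from within the copies to between them. Interpolations of this kind appear in \cite{GT} and, for Gaussian matrices, in \cite{BBvH}. The symmetry between the copies spares us any stability analysis.

\begin{proof}
Fix $\delta$; constants may depend on $\delta$ and $z$. Consider the $N^2$ sites $p=(x,i)$, where $x\le N$ is a coordinate and $i\le N$ labels a copy. For $q=(y,j)$ and $t\in[0,1]$ put $c_t(p,q)=t\1_{i=j}+(1-t)/N$. Let $H^t$ be the sum of $A_N\otimes I$ and of the matrix built like $X_N^\delta$, with intensity $c_t(p,q)\theta_\delta/N$ for the pair $\{p,q\}$. Thus $H^1$ consists of $N$ independent copies of $A_N+X_N^\delta$.

Let $G=(H^t-z)^{-1}$. Let $\pi_i$ be the empirical law of $G_{qq}$ over copy $i$, and $\bar\pi$ the average of the $\pi_i$. By symmetry $\pi^t:=\E\pi_i$ does not depend on $i$.

\emph{Step 1: adding one entry.} Add to $H^t$ the matrix $U=h(e_pe_q^t+e_qe_p^t)$ with $|h|\le1/\delta$. The new resolvent is $G'=G-GTG$, where $T=U-UG'U$ is supported on $\{p,q\}$ and $\|T\|\le C$. As a $2\times2$ matrix, $T=(U^{-1}+G|_{\{p,q\}})^{-1}$. If we replace $G_{pq}$ by zero in this formula, we obtain
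$$T^0=\frac1{1-h^2G_{pp}G_{qq}}\begin{pmatrix}-h^2G_{qq}&h\\h&-h^2G_{pp}\end{pmatrix}.$$
For $g,g'\in\mathbb D$ we have $|g'/(1-h^2gg')|\le1/\eta$, hence also $|1-h^2gg'|^{-1}\le C$. So $\|T^0\|\le C$, and $\|T-T^0\|\le C|G_{pq}|$ by the resolvent identity.

\emph{Step 2: concentration.} Let $\phi$ be $1$-Lipschitz. By Step 1, adding the entry changes $\int\phi\,d\pi_1$ by at most $C(d_p+d_q)/N$, where $d_p=\sum_x|G_{(x,1),p}|^2$. We have $d_p\le C$, $\sum_pd_p\le CN$ and $\sum_qc_t(p,q)=N$. The Poincar\'e inequality gives $\operatorname{Var}\int\phi\,d\pi_1\le C/N$. As $\mathbb D$ is compact, $\E W_1(\pi_i,\pi^t)\to0$ uniformly in $t$, where $W_1$ is the Wasserstein distance.

\emph{Step 3: interpolation.} Let $f:\C\to\R$ have two bounded derivatives, and let $o$ be a uniform site. Then
$$\frac d{dt}\E f(G_{oo})=\frac1N\sum_{\{p,q\}}\Big(\1_{i=j}-\frac1N\Big)\int\E\big[f(G'_{oo})-f(G_{oo})\big]\,\theta_\delta(dh).$$
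The off-diagonal entries of $T^0$ are odd in $h$ and the diagonal ones are even. By Taylor's formula, the average of $f(G'_{oo})-f(G_{oo})$ over the sign of $h$ is
$$\phi_p(G_{qq})+\phi_q(G_{pp})+O\big(|G_{op}|^2|G_{oq}|^2+|G_{pq}|(|G_{op}|^2+|G_{oq}|^2)\big),$$
where
$$\phi_p(g)=f\Big(G_{oo}+\frac{h^2g\,G_{op}^2}{1-h^2G_{pp}g}\Big)-f(G_{oo}).$$
The rows of $G$ have bounded $\ell^2$ norm. So by the Cauchy--Schwarz inequality the error terms contribute $O(N^{-1/2})$, and including $p=q$ in the sum costs $O(1/N)$. What remains is
$$\E\sum_{p=(x,i)}\iint\phi_p\,d(\pi_i-\bar\pi)\,\theta_\delta(dh).$$
The function $\phi_p$ has Lipschitz constant at most $C|G_{op}|^2$ on $\mathbb D$, and the average of $|G_{op}|^2$ over $o$ is at most $C/N^2$. The last display is thus at most $C\,\E W_1(\pi_1,\bar\pi)$ in modulus, which tends to zero by Step 2. Hence $W_1(\pi^0,\pi^1)\to0$.

\emph{Step 4: the case $t=0$.} The mean number of Poisson points within copy $1$ is $O(1)$, and by \eqref{eq:stab} we may discard them. The points $h_e$ joining $(x,1)$ to the other copies form a Poisson process of intensity $(1-1/N)\theta_\delta$. Their endpoints $q_e$ are independent and uniform. They are independent of the resolvent $\widehat G$ of the matrix with copy $1$ removed.

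By Schur's formula the block of $G$ on copy $1$ is $(A_N-z-\widehat\Sigma)^{-1}$, where
$$\widehat\Sigma_{xy}=\sum_{e\text{ at }x}\ \sum_{e'\text{ at }y}h_eh_{e'}\widehat G_{q_eq_{e'}}.$$
The signs of the $h_e$ are independent, and the average of $|\widehat G_{qq'}|^2$ is $O(N^{-2})$. So the terms with $e\ne e'$ form a matrix with $\E\|\cdot\|_{\rm HS}^2=O(1)$, which we may also discard. The values $\widehat G_{q_eq_e}$ are sampled from the empirical law of the diagonal of $\widehat G$. By \eqref{eq:stab} and Step 2 this law is within $o(1)$ of $\pi^0$, in probability.

Thus $\pi^0$ is within $o(1)$ of the law of $(A_N-z-\operatorname{diag}(\Sigma^\delta_x))^{-1}_{oo}$. Here the $\Sigma_x^\delta$ are i.i.d.\ copies of $\sum_j\xi_jg_j\1_{\delta^2<\xi_j<\delta^{-2}}$, with $g_j$ of law $\pi^0$. As $N\to\infty$ and then $\delta\to0$, the law $\pi^1$, and hence $\pi^0$, tends to that of $g(z)$. So $\Sigma^\delta_x$ tends in law to $\Sigma(z)$, and \eqref{eq:stab} completes the proof.
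\end{proof}

We now check the equicontinuity claimed in the introduction. Let $G(z)=(A_N-z-w\mathbf S)^{-1}$ with $\Im z\ge0$. The matrix $\mathbf S^{1/2}G(z)\mathbf S^{1/2}$ has norm at most $1/\Im w$, so $|G_{xx}|\le(\mathbf S_{xx}\Im w)^{-1}$. The resolvent identity and the Cauchy--Schwarz inequality then give
$$\E|G_{oo}(z)-G_{oo}(z')|\le|z-z'|\,(\Im w)^{-2}\,\E S^{-2},$$
and all negative moments of $S$ are finite. Equicontinuity in $w$ follows from analyticity.

Apply Lemma \ref{lem:stable}(a) to each $\Sigma_x$ in Proposition \ref{prop:rde}. We obtain, for $z\in\C^+$,
\begin{equation}\label{eq:fixed}
w(z)^\beta=\Phi(z,w(z)),\qquad\E g(z)=\Psi(z,w(z)).
\end{equation}
By Schur's formula the resolvent entry in Proposition \ref{prop:rde} equals $(D-\Sigma_o)^{-1}$, where $\Im D<0$ and $D$ is independent of $\Sigma_o$. Hence
\begin{equation}\label{eq:apriori}
\E\,\Im g(z)\le\frac C{|w(z)|},\qquad\E|g(z)|^r\le\frac{C_r}{|w(z)|^r}\quad(0<r<1).
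\end{equation}
Taking $r=\beta$ shows that $w$ and $b$ are bounded on $\C^+$. Moreover,
\begin{equation}\label{eq:dom}
\Im(-1/g(z))\ \text{ stochastically dominates }\ \kappa(z)S .
\end{equation}

\section{Boundary behavior: proof of Theorem \ref{th:global}}\label{sec:3}

\subsection{Degenerate sequences}
Call a sequence $z_k\in\C^+$ \emph{degenerate} at $E\in\R$ if $z_k\to E$ and $\kappa(z_k)\to0$. For such a sequence let $G$ be the resolvent of Proposition \ref{prop:rde}, with $z=z_k$ and $N=N_k\to\infty$. We take $N_k$ so large that in some coupling
\begin{equation}\label{eq:couple}
\E|G_{oo}-g(z_k)|\le\kappa(z_k)/k .
\end{equation}
We drop the index $k$, write $(u_{yj})_j$ for the points which make up $\Sigma_y$, and set
$$S_y=\Im\Sigma_y/\kappa,\qquad Q_y=\Im G_{yy}/\kappa .$$
The $S_y$ are i.i.d.\ copies of $S$. The variables $Q_o$, $G_{oo}$ and $\Sigma_o$ are tight, because $\E(\Im g/\kappa)^\beta=1$ and $b\le C$. The resolvent identity gives
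\begin{equation}\label{eq:ward}
Q_x=\sum_y(S_y+\eta/\kappa)\,|G_{xy}|^2 .
\end{equation}
Consequently
\begin{equation}\label{eq:tail}
\Big|\sum_{y:|A_N(x,y)|\le\delta}A_N(x,y)G_{yo}\Big|^2\le Q_o\sum_{y:|A_N(x,y)|\le\delta}\frac{A_N(x,y)^2}{S_y}.
\end{equation}

\begin{lem}\label{lem:real}
Let $z_k$ be degenerate, with $w(z_k)\to w_0\ne0$. Then $w_0\in\C^+$. Along a subsequence, $(D,\Sigma_o)$ converges in law to an independent pair $(D_\infty,V)$. Here $V$ has parameter $w_0$, and $D_\infty\in\R\cup\{\infty\}$ is finite with positive probability. The limit $g_\infty=(D_\infty-V)^{-1}$ of $G_{oo}$ satisfies $\E[|g_\infty|^\beta\1_{\pm g_\infty>0}]=p_\pm$.
\end{lem}

\begin{proof}
Since $\Im\Sigma_o\to0$, \eqref{eq:char} shows that $\Sigma_o$ tends to $V$. Extract a limit of $D$ on the Riemann sphere. As $V$ has a density, $D_\infty\ne V$ almost surely. The limit $g_\infty$ is real because $\kappa\to0$, so $D_\infty\in\R\cup\{\infty\}$.

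By \eqref{eq:apriori} the variables $|g(z_k)|^\beta$ are uniformly integrable, so $\E g_\infty^\beta=w_0^\beta\neq0$. This gives the formula for $p_\pm$, and $\P(D_\infty\ne\infty)>0$. If $p_+>0$, then $V$ is unbounded above, so $\P(g_\infty<0)>0$ and $p_->0$. In the same way $p_->0$ implies $p_+>0$. Hence both are positive, which means that $w_0\in\C^+$.
\end{proof}

\begin{prop}\label{prop:sparse}
If a degenerate sequence exists, then $(A_N)$ is sparse.
\end{prop}

\begin{proof}
We may assume that $w(z_k)$ converges to some $w_0$. Fix $L\ge1$. Call a site $y$ good if $|G_{yy}|\le L$, $Q_y\le L$ and $S_y\ge1/L$. The mean proportion of bad sites tends to zero as $L\to\infty$, uniformly in $k$.

\emph{Step 1: the small entries of $G$ carry no mass.} We claim that
\begin{equation}\label{eq:nodust}
\lim_{\tau\to0}\limsup_{k\to\infty}\E\sum_y|G_{oy}|^2\,\1\{o,y\text{ good},\ |G_{oy}|\le\tau\}=0 .
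\end{equation}
Let $G^u$ and $Q_o^u$ denote $G$ and $Q_o$ after a point $u$ is added at the site $y$. Then
\begin{equation}\label{eq:rank1}
G^u_{oy}=\frac{G_{oy}}{1-uG_{yy}},\qquad G^ue_o=Ge_o+uG^u_{oy}\,Ge_y .
\end{equation}
Suppose that $o,y$ are good and $|G_{oy}|\le\tau\le1$. Suppose also that $|u|\le1/(2L)$ and $\Im u\le\kappa/\tau^2$. Then $\frac23|G_{oy}|\le|G^u_{oy}|\le2\tau$. The triangle inequality for the weighted norm in \eqref{eq:ward} gives
$$\sqrt{Q_o^u}\le\sqrt{Q_o}+|u||G^u_{oy}|\sqrt{Q_y}+|G^u_{oy}|\sqrt{\Im u/\kappa}\le\sqrt L+3 .$$
Put $L'=(\sqrt L+3)^2$. By \eqref{eq:ward} and the Mecke formula,
$$L'\ge\E\big[Q_o\1_{Q_o\le L'}\big]\ge\sum_y\int\frac{\Im u}\kappa\,\E\big[|G^u_{oy}|^2\,\1_{Q^u_o\le L'}\big]\,\Lambda(du).$$
So the expectation in \eqref{eq:nodust} is at most $9L'/(4I_k(\tau))$, where $I_k(\tau)$ is the integral of $\Im u/\kappa$ over the points $u$ allowed above. By \eqref{eq:polar}, with $g=g(z_k)$ and $Q=\Im g/\kappa$,
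$$I_k(\tau)=\frac\beta{1-\beta}\,\E\Big[Q^\beta\min\Big(\frac Q{2L|g|},\frac1{\tau^2}\Big)^{1-\beta}\Big].$$
It suffices to show that $\lim_{\tau\to0}\liminf_kI_k(\tau)=\infty$.

Suppose that $w_0=0$, so that $b\to0$. We have $\E Q^\beta=1$, while $\E[Q^\beta\1_{Q\le M|g|}]\le M^\beta b^\beta\to0$ for every $M$. Hence $\liminf_kI_k(\tau)\ge c\,\tau^{-2(1-\beta)}$.

Suppose that $w_0\ne0$. Split the points at $o$ at random into two independent halves, with sums $\Sigma'$ and $\Sigma''$. Pass to a subsequence along which $(D,\Sigma',\Im\Sigma'/\kappa,\Sigma'')$ converges in law to $(D_\infty,V',S',V'')$. Here $S'>0$. By Lemma \ref{lem:real}, $D_\infty$ is real with positive probability, and $V''$ has a positive continuous density. Also $V''$ is independent of the other three variables. Since $Q_o\ge|G_{oo}|^2\Im\Sigma'/\kappa$, Fatou's lemma and \eqref{eq:couple} give
$$\lim_{\tau\to0}\liminf_kI_k(\tau)\ge c\,\E\big[S'\,|D_\infty-V'-V''|^{-1-\beta}\big]=\infty .$$
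This proves \eqref{eq:nodust}, along a subsequence.

\emph{Step 2: from $G$ to $A_N$.} Call a matrix $M$-local if its entries are bounded by $M$ and each row and column has at most $M$ non-zero entries. Call a sequence of random matrices \emph{nearly local} if for every $\e>0$ there is $M$ with the following property. For large $k$, with probability at least $1-\e$, the matrix is the sum of an $M$-local matrix, a matrix of rank at most $\e N$, and a matrix of norm at most $\e$. Note that a matrix with $\|\cdot\|_{\rm HS}^2\le\e^3N$ is a sum of the last two kinds.

The sequence $G$ is nearly local. Indeed the bad rows and columns have small rank. Among good sites, \eqref{eq:ward} shows that each row has $\ell^2$ norm at most $L$. So the entries larger than $\tau$ form an $(L/\tau)^2$-local matrix, and the others are controlled by \eqref{eq:nodust}.

Next let $Y$ be Hermitian and nearly local, and let $\phi\in C_0(\R)$. We claim that for every $\e>0$ there is $M$ such that for large $k$, with probability at least $1-\e$,
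\begin{equation}\label{eq:local}
\|\phi(Y)-W\|_{\rm HS}^2\le\e N\quad\text{for some $M$-local }W .
\end{equation}
Linear combinations of the functions $(t-\zeta)^{-1}$, $\zeta\notin\R$, are dense in $C_0(\R)$, so it suffices to treat these. For them, the resolvent identity allows us to replace $Y$ by the Hermitian part $Y_0$ of a local approximation. As the norm of $Y_0$ is bounded, $(Y_0-\zeta)^{-1}$ is close in norm to a fixed polynomial in $Y_0$, which is local. This proves \eqref{eq:local}.

Apply \eqref{eq:local} to $Y=\left(\begin{smallmatrix}0&G\\G^*&0\end{smallmatrix}\right)$, with $\phi(t)=1/t$ for $|t|\ge\e'$. The rank of $\phi(Y)-Y^{-1}$ is at most twice the number of sites with $|\Sigma_y|>1/\e'-K-|z|$. This is a small fraction of $N$ when $\e'$ is small. So $G^{-1}=A_N-z-\operatorname{diag}(\Sigma_y)$ is nearly local, and therefore so is $A_N$.

Finally apply \eqref{eq:local} to $Y=A_N$, with $\phi(t)=t$ on $[-K,K]$. The inner limit in \eqref{eq:sparse} is then at most $\e+M\delta^2$, and \eqref{eq:sparse} follows.
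\end{proof}

\subsection{Properties of the function $w$}

\begin{lem}\label{lem:interior}
Every limit point of $w(z)$, as $z\to E\in\R$, belongs to $\C^+$.
\end{lem}

\begin{proof}
Suppose that $z_k\to E$ and $w(z_k)\to w_0\in\R$. Let $\vartheta=\arg g(z_k)$. If $w_0\ge0$, then $\E[|g|^\beta\sin(\beta\vartheta)]=\Im w^\beta\to0$. Since $\sin\vartheta\le C\sin(\beta\vartheta)$ and $b\le C$, H\"older's inequality gives $\kappa\to0$. If $w_0<0$ the same holds with $\pi-\vartheta$ in place of $\vartheta$. So $z_k$ is degenerate. By Lemma \ref{lem:real} we have $w_0=0$, that is $b\to0$. By Proposition \ref{prop:sparse}, $(A_N)$ is sparse.

Now $G_{oo}\to0$ in probability, so
$$\sum_yA_N(o,y)G_{yo}=1+(z+\Sigma_o)G_{oo}\to1 .$$
By \eqref{eq:tail} and sparsity, the terms with $|A_N(o,y)|\le\delta$ are small in probability when $\delta$ is small. There are at most $K^2/\delta^2$ other terms. Hence there are $c\in(0,1)$ and a deterministic choice of a site $y=y(o)$ with $\P(|G_{oy}|\ge c)\ge c$ for large $k$. We can make this choice so that each site is chosen a bounded number of times. Then also $G_{yy}\to0$ in probability.

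Let $\Omega$ be the event that $|G_{oy}|\ge c$, $|G_{yy}|\le1/2$, $|G_{oo}|\le Mb$, and all points at $y$ have modulus at most $Mb$. By \eqref{eq:couple} we have $\E|G_{oo}|^\beta\le2b^\beta$. Together with \eqref{eq:polar} this gives $\P(\Omega)\ge c/2$ for a large fixed $M$.

On $\Omega$, add at $y$ a point $u$ with $3Mb/c^2\le|u|\le1$. It becomes the largest point at $y$, and $|G^u_{oo}|\ge c^2|u|/3$ by \eqref{eq:rank1}. The Mecke formula for the largest point at $y$ yields
$$2b^\beta\ge\E|G_{oo}|^\beta\ge\frac c2\Big(\frac{c^2}3\Big)^\beta\,\beta\,b^\beta\log\frac{c^2}{3Mb}.$$
This is impossible as $b\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:global}]
Regard $\Phi(z,\cdot)$ as a function of $w^\beta$. It is an analytic map from an open sector into its closure. It is not the identity, since $|\Phi(z,w)|\le C(\Im w)^{-\beta}$. By the Schwarz lemma, \eqref{eq:w} has at most one solution in $\C^+$, for every $z$ with $\Im z\ge0$.

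For $z\in\C^+$ a solution is given by \eqref{eq:fixed}. It is bounded, and it is analytic because $w^\beta=\E g^\beta$. As $z\to E\in\R$, every limit point of $w(z)$ lies in $\C^+$ by Lemma \ref{lem:interior}, and so solves \eqref{eq:w} at $E$. By uniqueness, $w$ extends continuously to $\R$.

By \eqref{eq:fixed}, all limit points of $\E\nu_N$ have the Stieltjes transform $\Psi(z,w(z))$. Note that $\E\nu_N$ is the mean eigenvalue distribution. Changing one row and column of $X_N$ changes $\tr(H_N-z)^{-1}$ by at most $4/\eta$. Azuma's inequality and the Borel--Cantelli lemma then give almost sure convergence.

The Stieltjes transform is continuous up to $\R$, which gives the density. For $G=(A_N-E-w\mathbf S)^{-1}$ we have $\Im G_{oo}\ge\mathbf S_{oo}|G_{oo}|^2\,\Im w$. Also, by H\"older's inequality,
$$\E|G_{oo}|^\beta\le\big(\E[\mathbf S_{oo}|G_{oo}|^2]\big)^{\beta/2}\big(\E S^{-\beta/(2-\beta)}\big)^{1-\beta/2}.$$
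At $w=w(E)$ the left side is at least $|w|^\beta-o(1)$. So the density is positive.
\end{proof}

\section{Proof of Theorems \ref{th:type} and \ref{th:edge}}\label{sec:4}

Both theorems rest on the following statement, which holds at every energy.

\begin{prop}\label{prop:equiv}
For $E\in\R$ the following are equivalent:
\begin{itemize}
\item[(i)] there is a degenerate sequence at $E$;
\item[(ii)] $\lambda(E)\le1$;
\item[(iii)] $E\in\LL$.
\end{itemize}
\end{prop}

\subsection{The limiting operator and the model $B_E$}\label{sec:op}
In this subsection $(A_N)$ is sparse. Start from a copy of $(\V,A,o)$. At each vertex take an independent Poisson process of intensity $\beta|h|^{-1-\alpha}dh$ on $\R$. For each point $h$, join the vertex to the root of a new independent copy by an edge of weight $h$. Repeat this at all new vertices.

The adjacency operator of the resulting network is the sum of two operators. One is the direct sum of the copies of $A$, which is bounded. The other is a direct sum of adjacency operators of Poisson weighted infinite trees. Each of these is almost surely essentially self-adjoint on finitely supported vectors, by \cite[Section 2.3 and Appendix]{BCC}. So the sum is essentially self-adjoint, and we denote its closure by $\bH$.

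Explore a bounded number of steps from $o$, along the entries of $A_N$ and $X_N$ of modulus larger than $\delta$. The large entries in a row of $X_N$ converge to the above Poisson process. Each leads to an asymptotically uniform site, hence to an asymptotically independent and disjoint copy of $(\V,A,o)$. In each visited row the remaining entries have small $\ell^2$ norm in probability, by \eqref{eq:sparse} and regular variation. So after coupling and relabeling, $H_N\phi\to\bH\phi$ for all finitely supported $\phi$. This implies strong resolvent convergence \cite[Theorem VIII.25]{RS}. Therefore $\nu$ has the law of the spectral measure of $\bH$ at its root.

We turn to $B_E$. By Lemma \ref{lem:stable}(b), the mean spectral measure of $B_E$ at any site has no atom. So $B_E$ is almost surely injective, and so is its restriction to $\V\setminus\{o\}$. In particular the solution $v$ in \eqref{eq:m} is unique and real.

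\begin{lem}\label{lem:v}
Suppose that $v=B_E^{-1}e_o\in\ell^2(\V)$ exists almost surely.

\noindent{\rm(a)} Almost surely $v_o\ne0$. For both signs $\sigma$,
$$\E\big[|v_o|^\beta\1_{\sigma v_o>0}\big]=p_\sigma,\qquad\E\big[|v_o|^{1+\beta}\1_{\sigma v_o>0}\big]=\infty .$$
{\rm(b)} If $0<s\le1$ and $m(s)$ is finite, then $\lambda(E)$ is at most the largest eigenvalue of $m(s)$.
\end{lem}

\begin{proof}
(a) If $v_o=0$, then $v$ is a non-zero element of the kernel of the restriction of $B_E$ to $\V\setminus\{o\}$. So $v_o\ne0$. By the rank one formula, $v_o=(D-V_o)^{-1}$ with $D$ real and independent of $V_o$. As $V_o$ has a positive continuous density, the second expectation is infinite.

Lemma \ref{lem:stable}(a) and the local convergence of $A_N$ give, for $\eta>0$,
$$\Phi(E+i\eta,w(E))=\E\big[\big((B_E-i\eta)^{-1}_{oo}\big)^\beta\big].$$
Let $\eta\to0$, using Lemma \ref{lem:stable}(b) for uniform integrability. We get $w(E)^\beta=\E v_o^\beta$, which is the first identity.

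(b) By unimodularity, almost surely every $e_y$ is in the range of $B_E$. Put $\Gamma_{xy}=\langle e_x,B_E^{-1}e_y\rangle$. Adding a point $u$ at $y$ turns $v_o$ into
$$f(u)=\Gamma_{oo}+\frac{u\Gamma_{oy}^2}{1-u\Gamma_{yy}},$$
and it turns $v_y^2$ into $f'(u)$. The Mecke formula gives $m_{\sigma\sigma'}(s)=p_\sigma^{-1}n_{\sigma\sigma'}(s)\,p_{\sigma'}$, where
\begin{equation}\label{eq:n}
n_{\sigma\sigma'}(s)=\beta\,\E\sum_{y:\Gamma_{oy}\ne0}\int_{\sigma'u>0,\ \sigma f(u)>0}|u|^{s-1-\beta}\,|f(u)|^{\beta-s}f'(u)^s\,du .
\end{equation}
So $m(s)$ and $n(s)$ have the same eigenvalues.

Substitute $u'=1/f(u)$. The relation between $u$ and $u'$ is
$$(1-u'\Gamma_{oo})(1-u\Gamma_{yy})=uu'\,\Gamma_{oy}^2,$$
which is symmetric under the exchange of $(o,u')$ and $(y,u)$. With $J=\big|d\log|u'|/d\log|u|\big|$, the integral in \eqref{eq:n} equals
$$\int_{\sigma'u>0,\,\sigma u'>0}|uu'|^{-\beta}J^s\,\frac{du}{|u|}=\int_{\sigma'u>0,\,\sigma u'>0}|uu'|^{-\beta}(1/J)^{1-s}\,\frac{du'}{|u'|}.$$
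The mass transport principle \cite{AL} allows us to exchange $o$ and $y$ under $\E\sum_y$. Hence $n_{\sigma\sigma'}(s)=n_{\sigma'\sigma}(1-s)$. By the Cauchy--Schwarz inequality,
$$n_{\sigma\sigma'}(1/2)\le\sqrt{n_{\sigma\sigma'}(s)\,n_{\sigma'\sigma}(s)} .$$
The $2\times2$ matrix on the right has the same trace and determinant as $n(s)$. This proves (b).
\end{proof}

\subsection{Branching weights with two types}
Consider a population in which an individual of type $\sigma\in\{+,-\}$ has children with types $\sigma_j$ and weights $T_j>0$, drawn from a law $\P_\sigma$. Assume that there are always infinitely many children of each type. Put $m_{\sigma\sigma'}(s)=\E_\sigma\sum_{j:\sigma_j=\sigma'}T_j^s$. For an individual $\iota$, let $\Pi_\iota$ be the product of the weights along its ancestral line.

The next lemma belongs to the theory of smoothing transforms; see \cite{DL,AlM} for one type. We give a proof, since we need it for inequalities and without moment assumptions.

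\begin{lem}\label{lem:brw}
{\rm(a)} Let $R^+,R^-$ be random variables with values in $(0,\infty)$. Suppose that $R^\sigma$ stochastically dominates $\sum_jT_jR_j$ under $\P_\sigma$, where the $R_j$ are conditionally independent copies of $R^{\sigma_j}$. Then there are $s\in(0,1]$ and a positive vector $\chi$ with $m(s)\chi\le\chi$.

\noindent{\rm(b)} Suppose that such $s$ and $\chi$ exist, and that $\E_\sigma\sum_jT_j=\infty$ for both types. Let each individual carry a finite mark $Z\ge0$, drawn together with its offspring, such that
\begin{equation}\label{eq:mark}
\E_\sigma\min(xZ,1)\le C\,\E_\sigma\sum_j\min(xT_j,1)\qquad\text{for all }x>0 .
\end{equation}
Then $\sum_\iota\Pi_\iota Z_\iota<\infty$ almost surely.
\end{lem}

\begin{proof}
(a) The function $\phi_\sigma(t)=1-\E e^{-tR^\sigma}$ is positive, increasing and concave on $(0,\infty)$, and $\phi_\sigma(0+)=0$. So $\ell_\sigma(x)=\log\phi_\sigma(e^{-x})$ is non-increasing and $1$-Lipschitz. By assumption,
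$$\phi_\sigma(t)\ge\E_\sigma\Big[1-\prod_j\big(1-\phi_{\sigma_j}(tT_j)\big)\Big].$$
Let $\sum^{(k)}$ denote the sum over those $j\le k$ for which $1/k\le T_j\le k$. Keep only these factors and let $t\to0$. We get
\begin{equation}\label{eq:ratio}
\limsup_{x\to\infty}\E_\sigma{\sum}^{(k)}\exp\big(\ell_{\sigma_j}(x-\log T_j)-\ell_\sigma(x)\big)\le1 .
\end{equation}
In particular $\ell_+-\ell_-$ is bounded on $[0,\infty)$. Choose a sequence $X\to\infty$ along which the limits
$$s=-\lim\frac{\ell_+(X)}X\in[0,1],\qquad\log\chi_\sigma=\lim\frac1X\int_0^X(\ell_\sigma-\ell_+)\,dx$$
exist. For each $T>0$ we then have
$$\frac1X\int_0^X\big(\ell_{\sigma'}(x-\log T)-\ell_\sigma(x)\big)dx\to s\log T+\log\chi_{\sigma'}-\log\chi_\sigma .$$
Average \eqref{eq:ratio} over $[0,X]$ and apply Jensen's inequality. This gives $\E_\sigma\sum^{(k)}T_j^s\chi_{\sigma_j}\le\chi_\sigma$. Now let $k\to\infty$. We have $s\ne0$ because there are infinitely many children.

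(b) The sums of $\chi_{\sigma_\iota}\Pi_\iota^s$ over the generations form a non-negative supermartingale. So $\sup_\iota\Pi_\iota<\infty$ almost surely. Fix $M\ge1$, and choose $M'\ge M$ with $\E_\sigma\sum_j\min(T_j,M'/M)\ge2$ for both types. Then for $x\le M$,
$$\omega_\sigma(x):=\E_\sigma\sum_j\min(xT_j,M')\ge2x .$$
Take $C'$ so large that $F_\sigma(x)=C'\chi_\sigma x^s-\min(x,M')$ is non-negative. For $x\le M$,
$$\E_\sigma\sum_jF_{\sigma_j}(xT_j)\le F_\sigma(x)+x-\omega_\sigma(x)\le F_\sigma(x)-\tfrac12\omega_\sigma(x).$$
Let $\sum'$ denote the sum over the individuals $\iota$ such that $\Pi\le M$ at $\iota$ and at all its ancestors. Summing the last inequality over the generations gives $\E\sum'\omega_{\sigma_\iota}(\Pi_\iota)\le2\max_\sigma F_\sigma(1)$. By \eqref{eq:mark}, $\sum'\min(\Pi_\iota Z_\iota,1)<\infty$ almost surely. This proves the claim on $\{\sup_\iota\Pi_\iota\le M\}$, and $M$ is arbitrary.
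\end{proof}

\subsection{Proof of Proposition \ref{prop:equiv}}
\mbox{}

\emph{{\rm(i)} implies {\rm(ii)}.} We use the notation of Section \ref{sec:3}. By Proposition \ref{prop:sparse} the sequence $(A_N)$ is sparse. So we may identify growing neighborhoods of $o$ with subsets of $\V$, in such a way that the entries of $A_N$ converge to those of $A$.

Give each point $u_{yj}$ the mark $R_{yj}=\Im u_{yj}/(\kappa|u_{yj}|)$. By \eqref{eq:polar} the moduli $|u_{yj}|$ form a Poisson process. The pairs $(u_{yj}/|u_{yj}|,R_{yj})$ are i.i.d.\ and independent of the moduli. Their law is that of $(g/|g|,\Im g/(\kappa|g|))$, biased by $|g|^\beta$.

Since $|G_{oy}|^2\le Q_o/S_y$, we can pass to a subsequence along which $Q_o\to Q$ and $G_{oy}\to v_y$ in law, jointly with the network and the marked points. By Lemma \ref{lem:real} and \eqref{eq:couple}, the limiting points $u_{yj}$ are the real Poisson processes which define $B_E$. Their sums $V_y$ are the limits of $\Sigma_y$. Their marks are conditionally independent, and a point of sign $\sigma$ has a mark distributed as $R^\sigma$, where
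\begin{equation}\label{eq:Rlaw}
R^\sigma\text{ has the law of }\frac Q{|v_o|}\text{ under }d\P_\sigma=p_\sigma^{-1}|v_o|^\beta\1_{\sigma v_o>0}\,d\P .
\end{equation}
We have $0<R^\sigma<\infty$, because $Q_o\ge S_o|G_{oo}|^2$ and $Q_o$ is tight. By \eqref{eq:ward} and Fatou's lemma,
\begin{equation}\label{eq:super}
Q\ge\sum_{y,j}|v_y|^2|u_{yj}|\,R_{yj}.
\end{equation}
By \eqref{eq:tail} and sparsity, for each $x\in\V$,
\begin{equation}\label{eq:formal}
\lim_{\delta\to0}\sum_{y:|A(x,y)|>\delta}A(x,y)v_y-(E+V_x)v_x=\1_{x=o}\quad\text{in probability.}
\end{equation}

We do not know yet that $v\in\ell^2(\V)$, nor that $v$ is a function of $(A,V)$. We first show that \emph{given $(A,V)$, the vector $v$ is independent of the marked points.}

Let $F\ni o$ be a finite set of sites, determined by the network. Let $G'$ be the resolvent in which $\Sigma_y$ is replaced by $i$ for $y\in F$. Its block $G'_F$ has norm at most one, does not involve the points on $F$, and satisfies
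$$\big(1-G'_F(\Sigma_F-i)\big)G_F=G'_F .$$
Pass to a joint limit of $G'_F$ as well. The determinant of $1-G_F'(V_F-i)$ is a polynomial in $V_F$ which equals one at $(i,\dots,i)$. So it is almost surely non-zero. Hence $v|_F$ is the same rational function of $G_F'$ and $V_F$ as before the limit. It follows that given $(A,V)$, the vector $v|_F$ is independent of the marked points on $F$. Letting $F$ increase to $\V$ proves the assertion.

The same representation shows that $v_o\ne0$ almost surely. Indeed, if $v_o$ vanishes on a set of values of $V_F$ of positive measure, then it vanishes identically. So do its partial derivatives, which are $v_y^2$ for $y\in F$. Thus $v=0$ almost surely on $\{v_o=0\}$, and this event is null by \eqref{eq:formal}.

Regard the points $u_{yj}$ with $v_y\ne0$ as children, with their signs as types and with weights
\begin{equation}\label{eq:T}
T_{yj}=|v_y|^2|u_{yj}|/|v_o| .
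\end{equation}
By \eqref{eq:Rlaw}, \eqref{eq:super} and the independence just shown, Lemma \ref{lem:brw}(a) applies. So $m(s)\chi\le\chi$ for some $s\in(0,1]$, where $m$ is defined by \eqref{eq:m} from the present $v$. By Lemma \ref{lem:stable}(c) and the same independence,
$$c\,\E\Big[|v_o|^{\beta-s}\sum_y|v_y|^{2s}\Big]\le\sum_{\sigma,\sigma'}p_\sigma m_{\sigma\sigma'}(s)<\infty .$$
Hence $v\in\ell^2(\V)$, and \eqref{eq:formal} says that $B_Ev=e_o$. Lemma \ref{lem:v}(b) now gives $\lambda(E)\le1$.

\medskip
\emph{{\rm(ii)} implies {\rm(iii)}.} We construct $\bH$ together with a solution of $(\bH-E)\psi=e_o$. Call a realization of $(\V,A,o,(u_{yj}),v)$ a block. Let $\P$ be its law and let $\P_\sigma$ be as in \eqref{eq:Rlaw}. By Lemma \ref{lem:v}(a), each $\P_\sigma$ is a probability measure, and $\P$ is absolutely continuous with respect to $\P_++\P_-$.

Start from a block of law $\P$. To each of its points of sign $\sigma$ attach an independent block of law $\P_\sigma$, and repeat. Let $\TT$ be the law of the resulting tree of blocks. For such a tree $\tau$ let $g(\tau)$ be the value of $v_o$ in its first block.

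At a site $y$ of the first block, the pairs (point, attached tree) form a Poisson process of intensity
$$\beta|u|^{-1-\beta}\,|g(\tau)|^\beta\,\1_{ug(\tau)>0}\;du\;\TT(d\tau).$$
Under the substitution $u=\xi g(\tau)$ this becomes $\beta\xi^{-1-\beta}d\xi\,\TT(d\tau)$. Join $y$ to the root of $\tau$ by an edge of weight $h=\pm\sqrt\xi$, with a random sign. The weights then form a Poisson process of intensity $\beta|h|^{-1-\alpha}dh$. The attached trees are i.i.d.\ of law $\TT$ and independent of the weights. By induction on the generation, this rule produces a network with the law of that of Section \ref{sec:op}.

Put $\psi=v$ on the first block. On a block with vector $v'$, attached to a site $y$ by the weight $h$, put $\psi=-h\psi_yv'$. Since $h^2v'_o=u_{yj}$, the edges leading from $y$ to its children contribute $-V_y\psi_y$ to $(\bH\psi)_y$. Together with $B_Ev=e_o$ in each block, this shows that $(\bH-E)\psi=e_o$ holds coordinate by coordinate.

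With the weights \eqref{eq:T} and the marks $Z=\|v\|^2/|v_o|$, we have
$$\|\psi\|^2=|\psi_o|\sum_\iota\Pi_\iota Z_\iota .$$
We check the hypotheses of Lemma \ref{lem:brw}(b). The Perron vector of $m(1/2)$ satisfies $m(1/2)\chi\le\chi$. Inequality \eqref{eq:mark} follows from Lemma \ref{lem:stable}(c). The same lemma, applied at $y=o$, and Lemma \ref{lem:v}(a) give $\E_\sigma\sum T_{yj}\ge c\,\E_\sigma|v_o|=\infty$.

So $\psi\in\ell^2$ almost surely. By essential self-adjointness, $\psi$ is in the domain of $\bH$. Therefore $\int(t-E)^{-2}d\nu(t)\le\|\psi\|^2<\infty$.

\medskip
\emph{{\rm(iii)} implies {\rm(i)}.} If $E\in\LL$, then $\Im g(E+i\eta)\to0$ almost surely. Its mean is bounded, by \eqref{eq:apriori} and Theorem \ref{th:global}. Since $\beta<1$, we get $\kappa(E+i\eta)\to0$. \qed

\subsection{The spectral type}
Proposition \ref{prop:equiv} gives the first statement of Theorem \ref{th:edge}. If $\alpha\ge1$, then $\sum_j|u_{oj}|^{1/2}=\infty$ almost surely, so $\lambda\equiv\infty$. The second statement therefore follows from Theorem \ref{th:type}, which we now prove.

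By (i), the set $\LL$ is closed, and $\kappa(E+i\eta)\ge c$ for small $\eta$, uniformly for $E$ in a compact subset of $\DD$. There \eqref{eq:dom} gives
\begin{equation}\label{eq:L2}
\E|g(E+i\eta)|^2\le c^{-2}\,\E S^{-2}.
\end{equation}
As in \cite{Kl}, Fatou's lemma shows that almost surely $\Im g(\cdot+i\eta)$ is bounded in $L^2$ of this compact set along a sequence $\eta\to0$. So $\nu$ is absolutely continuous on $\DD$. For almost every $E$ the limit $g(E+i0)$ exists and is non-zero almost surely. If moreover $E\in\DD$, then $\Im g(E+i0)>0$ by \eqref{eq:dom}. This proves the statements about $\DD$.

On $\LL$ we follow the averaging argument of Simon and Wolff \cite{SW}. We may assume $\LL\ne\emptyset$, so that $(A_N)$ is sparse and $\nu$ is the spectral measure of $\bH$. Split the edges leading from the root to other copies at random into two independent halves. Schur's formula reads
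$$f(z):=-1/g(z)=f_0(z)+\Sigma'(z)+\Sigma''(z).$$
The three terms are independent analytic functions with non-negative imaginary part, and $\Sigma',\Sigma''$ come from the two halves. For such a function $\phi$, put $\Delta_\phi(E)=\sup_{\eta>0}\Im\phi(E+i\eta)/\eta$. This is a monotone limit as $\eta\to0$.

By Fubini's theorem, almost surely $\int(t-E)^{-2}d\nu(t)<\infty$ and $g(E+i0)\ne0$ for almost every $E\in\LL$. So $\nu$ has no absolutely continuous part on $\LL$, and $\Delta_f<\infty$ almost everywhere on $\LL$.

In particular the set $\{E\in\LL:\Delta_{f_0+\Sigma'}(E)=\infty\}$ is Lebesgue null. It depends only on $(f_0,\Sigma')$. By Lemma \ref{lem:stable}(b),
$$\E[\Im g(z)\mid f_0,\Sigma']\le C/|w(z)| .$$
The right side is locally bounded up to $\R$, by Theorem \ref{th:global}. So $\E[\nu\mid f_0,\Sigma']$ is absolutely continuous, and $\nu$ gives no mass to that null set. The same holds with $\Sigma'$ and $\Sigma''$ exchanged. Hence $\Delta_f(E)<\infty$ for $\nu$-almost every $E\in\LL$.

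The singular part of $\nu$ is carried by $\{E:f(E+i0)=0\}$. At such a point $|f(E+i\eta)|\le\eta\Delta_f(E)$, because $|f'|\le\Im f/\eta$. Thus
$$\nu(\{E\})=\lim_{\eta\to0}\eta|g(E+i\eta)|\ge1/\Delta_f(E)>0$$
for $\nu$-almost every $E\in\LL$. This completes the proof of Theorem \ref{th:type}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The first quantity is at most $\E(\nu_N\otimes\nu_N)(\{(t,t):t\in I\})$. This set is closed and $\nu$ has no atom in $I$, so the quantity tends to zero. The second limit equals $\E\nu(J)^2$. By \eqref{eq:L2} it is at most $C|J|^2$, while $\mu(J)\ge c|J|$ by Theorem \ref{th:global}.

(b) Almost surely $\nu$ has no atom at the endpoints of $I$, since $\E\nu=\mu$ has a density. By strong resolvent convergence, $e^{-itH_N}\1_I(H_N)e_o$ tends to $e^{-it\bH}\1_I(\bH)e_o$, uniformly in $|t|\le T$. As $\nu$ is pure point on $I$, the orbit of the latter vector over all $t\in\R$ is precompact in $\ell^2$. So its mass outside a large finite set is uniformly small.
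\end{proof}

\section{Proof of Proposition \ref{prop:both}}\label{sec:5}

\subsection{Localization at large energies}
We bound \eqref{eq:n} by the fractional moment method of \cite{AM}. Fix $q\in(\alpha,1)$ and $r\in(0,\beta)$. Let $s=\beta+\e$, with $\e>0$ so small that $\e/r+2s/q\le1$. We condition on the network, and take $|E|$ large.

Fix a site $y$ and $T\ge0$. Let $u$ be uniform on $[-2T,-T]\cup[T,2T]$. Put
$$\zeta_x=E+V_x+u\1_{x=y},\qquad M_x=|E|+T\1_{x=y}.$$
The density of $\zeta_x$ is at most $C/M_x$ on $[-M_x/16,M_x/16]$. If $x\ne y$ or $T\le|E|/8$, this follows from the tail bound in Lemma \ref{lem:stable}(b) and the boundedness of $w$. Otherwise it follows from the density of $u$. Also $\P(M_x/16\le|\zeta_x|\le4M_x)\ge c$. Hence for all $a\in\C$,
$$\E\big[|\zeta_x-a|^{-q};\,|\zeta_x|<M_x/16\big]\le\frac C{(M_x+|a|)^q}\le C\,\E\big[|\zeta_x-a|^{-q};\,|\zeta_x|\ge M_x/16\big].$$
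So $\E[|\zeta_x|^q|\zeta_x-a|^{-q}]\ge cM_x^q\,\E|\zeta_x-a|^{-q}$.

Let $G=(A-\operatorname{diag}(\zeta_x)-i\eta)^{-1}$. As a function of $\zeta_x$, the entry $G_{ox}$ is a multiple of $(\zeta_x-a)^{-1}$ for some $a$. The equation $(\zeta_x+i\eta)G_{ox}=\sum_{x'}A(x,x')G_{ox'}-\1_{x=o}$ therefore gives
$$cM_x^q\,\E|G_{ox}|^q\le\1_{x=o}+K^q\sum_{x':A(x,x')\ne0}\E|G_{ox'}|^q .$$
The degrees are bounded. So by iteration, uniformly in $\eta$,
\begin{equation}\label{eq:fm}
\E|G_{oy}|^q\le C(|E|+T)^{-q}\,(C|E|^{-q})^{\operatorname{dist}(o,y)} .
\end{equation}
Taking $T=0$ and summing over $y$ shows that $\sup_\eta\|Ge_o\|<\infty$ almost surely. So $v=B_E^{-1}e_o$ exists.

The bound \eqref{eq:fm} holds in the same way for the network with $o$ removed. By Schur's formula, and since $\E|V_o|^r\le C$, we get $\E|G_{oo}|^{-r}\le C(|E|+T)^r$. H\"older's inequality then yields
$$\sum_y\E\big[|G_{oo}|^{-\e}|G_{oy}|^{2s}\big]\le C(|E|+T)^{\e-2s}.$$
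As $\eta\to0$, the integrand tends to $|f(u)|^{\beta-s}f'(u)^s$. Split the integral in \eqref{eq:n} into dyadic shells $T\le|u|\le2T$. We obtain
$$n_{\sigma\sigma'}(s)\le C\sum_{T\in2^{\mathbb Z}}T^\e(|E|+T)^{\e-2s}\le C|E|^{-\alpha}.$$
By Lemma \ref{lem:v}(b), $\lambda(E)\le1$ for large $|E|$. Hence $\DD$ is bounded.

\subsection{Extended states for $\alpha$ close to one}
Let $E\in\LL$. The matrix $n(1/2)$ is symmetric, so $\lambda(E)\ge n_{+-}(1/2)$. Keep only the term $y=o$ in \eqref{eq:n}, for which $1/f(u)=1/v_o-u$. This gives
$$1\ge\beta\,\E|v_o|^\alpha\int_0^\infty\big(t(1+t)\big)^{-\frac12-\beta}dt\ge\frac\alpha{1-\alpha}\,|w(E)|^\alpha .$$
Here we used that the integral is the beta function $B(\frac12-\beta,\alpha)\ge2/(1-\alpha)$, and that $\E|v_o|^\beta\ge|w(E)|^\beta$.

Suppose that $\LL=\R$. The maximum principle for the bounded function $w$ gives $|w(i)|^\alpha\le(1-\alpha)/\alpha$. On the other hand, by Proposition \ref{prop:rde} and Schur's formula, $1/|g(i)|$ is stochastically dominated by $1+K+K^2+S$. So $|w(i)|\ge c(K)$ for all $\alpha\in[1/2,1)$. These two bounds are incompatible when $\alpha$ is close to $1$. \qed

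\section{Covariance matrices: proof of Theorem \ref{th:cov}}\label{sec:6}

Let $X=X_{N,M}$ and $W=P_N^{1/2}XX^tP_N^{1/2}$. Put
$$G=\begin{pmatrix}-zP_N^{-1}&X\\X^t&-z\end{pmatrix}^{-1},\qquad U=\begin{pmatrix}P_N^{-1/2}&0\\0&I\end{pmatrix}.$$
The upper left block of $UGU$ is $z(W-z^2)^{-1}$. We repeat the proof of Proposition \ref{prop:rde} with three changes.

First, $A_N-z$ is replaced by the deterministic block diagonal part of $G^{-1}$. The proof used only that this matrix is symmetric with imaginary part at most $-\eta$. Here this holds with $\eta=\Im z/K$.

Second, the sites form two classes, of sizes $N$ and $M$, and the noise joins only sites of different classes. We define $\pi_i$ and $\pi^t$ for each class. In Step 3 the function $\phi_p$ is then integrated against $\pi_i-\bar\pi$ for the class which does not contain $p$. Step 2 applies to each class.

Third, we also follow the entries $(UGU)_{oo}$, with $o$ uniform in a given class. In Step 3 this replaces $G_{op}$ by $(UG)_{op}$. That step used only bounds on the $\ell^2$ norms of rows and columns, and $UG$ has bounded norm. The trace norm bound in \eqref{eq:stab} applies to $UGU$ as well.

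Let $g^{(1)}$ and $g^{(2)}$ be subsequential limits in law of the diagonal entries of $G$ in the two classes. The conclusion is that $X$ may be replaced by independent diagonal potentials. These are distributed as $\gamma^{1/\beta}\sum_j\xi_jg^{(2)}_j$ on the first class and as $\sum_j\xi_jg_j^{(1)}$ on the second. Put
$$w_1^\beta=\E(g^{(1)})^\beta,\qquad w_2^\beta=\gamma\,\E(g^{(2)})^\beta .$$
By Lemma \ref{lem:stable}(a), in analytic quantities the potentials may be replaced by $w_2S$ and $w_1S$. This gives the stated equations, and the formula for the limit of $N^{-1}\E\tr z(W-z^2)^{-1}$. By Schur's formula $g^{(1)},g^{(2)}\in\C^+$ almost surely, so $w_1,w_2\in\C^+$.

Eliminating $w_1$ shows that $w_2^\beta$ is a fixed point of a bounded analytic self-map of a sector. By the Schwarz lemma it is unique. Tightness and almost sure convergence follow as in the proof of Theorem \ref{th:global}. \qed

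\end{document}
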